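# Covering Planar Metrics: Õ(1/ε) Trees Suffice, and O(1/ε) Do Not

Claude

*Autonomous unpublished manuscript*

**Abstract.** A tree cover of a metric is a family of dominating trees in which every distance is approximated by at least one tree. Chang, Conroy, Le, Milenković, Solomon, and Than proved that every planar metric has a cover with distortion $1+\varepsilon$ and $O(\varepsilon^{-3}\log(1/\varepsilon))$ trees. We determine the optimal number of trees up to a polylogarithmic factor.

- Every planar metric has a $(1+\varepsilon)$-tree cover of size $O(\varepsilon^{-1}\log^5(1/\varepsilon))$.
- Some planar graphs, even of treewidth two, require $\Omega(\varepsilon^{-1}\log(1/\varepsilon))$ trees.

The upper bound rests on a decomposition in which every region that reaches a fixed face is left through an approximate cut vertex. This lets one tree serve arbitrarily many levels of the decomposition.

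## 1 Introduction

Many distance problems are easy on trees. One way to solve them in a more complicated metric is to approximate it by a few trees and work in each tree separately. The cost of doing so is proportional to the number of trees.

An edge-weighted tree $T$ *dominates* a metric $(V,d)$ if $V\subseteq V(T)$ and $d_T\ge d$ on $V$. Steiner vertices are allowed. A *$(1+\varepsilon)$-tree cover* is a family of dominating trees such that every pair $u,v\in V$ has $d_T(u,v)\le(1+\varepsilon)d(u,v)$ in one of them. Its *size* is the number of trees. *Additive distortion* $+\beta$ means that the guarantee is $d_T(u,v)\le d(u,v)+\beta$ instead.

Low-dimensional Euclidean and doubling metrics have covers whose size does not depend on the number $n$ of points [ADM+95, BFN19]. For planar graphs, Bartal, Fandina, and Neiman [BFN19] obtained $O((\varepsilon^{-1}\log n)^2)$ trees. Chang et al. [CCL+23] removed the dependence on $n$ with a cover of size $O(\varepsilon^{-3}\log(1/\varepsilon))$, and they raised the following question.

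**Question 1.1.** *How does the optimal size of a $(1+\varepsilon)$-tree cover for planar metrics depend on $\varepsilon$?*

To our knowledge, their bound is the best published one that is independent of $n$. The best published lower bound that we know is $\tilde\Omega(\varepsilon^{-1/3})$, deduced in [CCL+26] from distance labeling.

### 1.1 Our contributions

**A nearly linear upper bound.** Our main result lowers the exponent from three to one.

**Theorem 1.2.** *For every $\varepsilon\in(0,1/2)$, every connected edge-weighted planar graph has a $(1+\varepsilon)$-tree cover of size $O(\varepsilon^{-1}\log^5(1/\varepsilon))$.*

**A superlinear lower bound.** A shortest path needs only $O(1/\varepsilon)$ portals, so one might hope for $O(1/\varepsilon)$ trees. This is impossible.

**Theorem 1.3.** *For every sufficiently small $\varepsilon>0$, some edge-weighted planar graph of treewidth two requires $\Omega(\varepsilon^{-1}\log(1/\varepsilon))$ trees in every $(1+\varepsilon)$-tree cover.*

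The answer to Question 1.1 is therefore $\varepsilon^{-1}\log^{\Theta(1)}(1/\varepsilon)$. We do not determine the power of the logarithm. In particular, we leave open whether Theorem 1.3 is tight.

### 1.2 Techniques

We use the reduction of [CCL+23] to additive distortion, but not their gridtrees or shortcut partitions. After scaling, the graph has radius $k=\Theta(1/\varepsilon)$ around a root, and we may incur additive error $O(1)$. Call the distance from the root the *height*.

A shortest-path separator can be handled by $O(k)$ stars centered at portals, in the manner of Thorup and Klein [Tho04, Kle02]. The difficulty is that a vertex may lie below many separators. We will pay for stars at only a few of them.

**Regions with gates.** For each integer $s$ we recursively decompose the subgraph above height $s$. We stop at regions that no longer reach its bottom boundary. Two Voronoi cells and the part below height $s$ can meet in very few ways, a fact familiar from planar Voronoi diagrams [Cab18]. Cutting at those places makes all vertices of a region that reaches the bottom see the outside in nearly the same way. Such a region has a *gate*, which acts as an approximate cut vertex.

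**Sharing trees between levels.** Consider shortest paths that come within distance $\mu$ of a fixed vertex. We show that each vertex has only $O(1)$ special levels, where stars may be needed. At all other levels it can stay in a fixed family of $O(\log k)$ trees, and the other endpoint of the pair attaches to these trees in one of $O(\mu)$ ways. The proof uses the crossing property of paths that start on one face, which also underlies the Monge technique [FR06].

**Choosing the height.** Every pair is handled at some scale $\mu$ and at one of $O(k/\mu)$ heights. Each height costs $O(\mu\log^3k)$ trees, for a total of $O(k\log^4k)$.

**The lower bound.** In our example, each level that a tree approximates well pushes its leaves further apart. The logarithm of this excess distance serves as a potential, and a harmonic sum produces the extra logarithmic factor.

### 1.3 Related work

Gupta, Kumar, and Rastogi [GKR01] covered planar graphs by $O(\log n)$ trees with distortion $3$. Covers with distortion $1+\varepsilon$ and size independent of $n$ exist for all minor-free graphs [CCL+24]. For a large constant distortion, three trees suffice [LPTT26]. The Euclidean analogue of Question 1.1 was answered up to a logarithmic factor in [CCL+26].

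## 2 Tree covers from pockets

### 2.1 Preliminaries

We use four known facts. A *root path* of a rooted tree is a path from a vertex to the root.

**Fact 2.1** ([CCL+23, Lemma 1.7]). *Suppose that every subset of a planar metric, of diameter $\Delta$, has a cover with additive distortion $+\varepsilon\Delta$ by $\tau(\varepsilon)$ trees of diameter $O(\Delta)$. Then the metric has a $(1+\varepsilon)$-tree cover of size $O(\tau(\Theta(\varepsilon))\log(1/\varepsilon))$.*

**Fact 2.2** ([RS84, Epp99]). *A planar graph $G$ with a rooted spanning tree has a tree decomposition in which every bag is a union of three root paths. Hence, for every vertex set $M$:*

*(a) Deleting some bag leaves at most $|M|/2$ vertices of $M$ in each component.*

*(b) There is a union $X\supseteq M$ of at most $2|M|$ bags such that the neighbors of each component of $G-X$ lie in two of these bags.*

For (b), choose a bag for each vertex of $M$ and close the chosen set under lowest common ancestors.

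**Fact 2.3** ([KPR93, KLMN04]). *For every $r>0$, a planar metric has $O(1)$ partitions into sets of diameter $O(r)$ such that every ball of radius $r$ lies in a set of one of the partitions.*

**Fact 2.4** ([CEV07, LW24]). *The balls of an edge-weighted planar graph have VC-dimension at most $4$.*

Until Section 5, $k$ is a sufficiently large power of two. The graph $G=(V,E)$ is connected and planar, with metric $d$ and edge lengths in $(0,1]$. It has a root $\rho$ such that every *height* $h(v)=d(\rho,v)$ is less than $k$. Fix a shortest-path tree from $\rho$.

**Theorem 2.5.** *$G$ has a cover with additive distortion $+O(1)$ by $O(k\log^4k)$ trees of diameter $O(k)$.*

*Proof of Theorem 1.2.* Given a subset of diameter $\Delta$, choose $\rho$ in it. Keep only the ball of radius $2\Delta$ around $\rho$, and delete edges longer than $2\Delta$. Distances within the subset do not change. Scale so that $4\Delta=k$, where $k=\Theta(1/\varepsilon)$, and subdivide long edges. Now apply Theorem 2.5 and Fact 2.1. ∎

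A *net* of a path is a maximal set of its vertices at pairwise distance greater than $1$ along the path.

A *partial tree* on $W\subseteq V$ is a tree of diameter $O(k)$ that contains $W$ and satisfies $d_T\ge d-O(1)$ on $W$. It *serves* a pair $u,v$ if $d_T(u,v)\le d(u,v)+O(1)$. All hidden constants are absolute.

Partial trees on disjoint sets can be *merged* into one dominating tree of diameter $O(k)$ that serves the same pairs. Add each missing vertex as a one-vertex tree. Move each vertex of $G$ to the end of a new pendant edge of suitable constant length. Then join every tree to a new center by an edge of length $k$.

### 2.2 Reduction to a single height

For an integer $1\le s<k$, let $K_s$ be the subgraph induced by the vertices of height at least $s$. Sections 3 and 4 prove the following.

**Theorem 2.6.** *There are disjoint vertex sets in $K_s$, called $s$-pockets, with two properties.*

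- [Anchors.] *Each pocket has at most six anchors in $V$. Every vertex $v$ of the pocket is within distance $h(v)-s+2$ of one of them.*
- [Covering.] *Let $x\in V$ and $\mu\ge1$, and let $W$ have diameter $O(k)$ in the metric of $K_s$. Call a pair **demanded** if it has a shortest path in $G$ that lies in $W$, comes within distance $\mu$ of $x$, and is not contained in a pocket. Then $O(\mu\log^3k)$ partial trees on $W$ serve all demanded pairs.*

*Proof of Theorem 2.5.* Declare $V$ to be the only $0$-pocket, with anchor $\rho$. For each $s\ge1$, apply Fact 2.3 with $r=2k$ to the components of $K_s$.

Let $\gamma$ be a shortest path, let $m$ be its minimum height, and put $s_j=2^j\lfloor m/2^j\rfloor$. Take the least $j\ge0$ such that $\gamma$ lies in an $s_j$-pocket $X$. Then $j\le\log_2k$, and $\gamma$ comes within distance $2^j+2$ of an anchor $x$ of $X$.

If $j=0$, the star on $X$ centered at $x$, with edge lengths given by $d$, serves the endpoints of $\gamma$. These stars merge into $O(k)$ trees.

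If $j\ge1$, then $s_{j-1}\ge1$. The path $\gamma$ lies in $K_{s_{j-1}}$ but in none of its pockets. It also lies in a set $Y$ of one of the partitions of $K_{s_{j-1}}$. So its endpoints are demanded for $x$, $W=X\cap Y$ and $\mu=2^j+2$.

Fix $j$ and $s_{j-1}$, which determine $s_j$. Fix also the partition and the index of the anchor. The resulting sets $W$ are disjoint, so their partial trees merge into $O(2^j\log^3k)$ trees. There are $O(k/2^j)$ values of $s_{j-1}$. Summing over $j$ gives $O(k\log^4k)$ trees. ∎

## 3 A hierarchy of regions

Fix $s$, write $K=K_s$, and let $\delta\ge d$ be the metric of $K$. Distances and neighbors in this section refer to $K$.

A *foot* is a vertex of $K$ whose parent in the shortest-path tree is outside $K$. The *stem* of a vertex is the part of its root path in $K$. It ends at a foot and has length less than $k$. Contracting the connected graph $G-V(K)$ to a vertex $\hat\rho$ gives a plane graph $K^+$ in which $\hat\rho$ is adjacent to every foot.

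**Definition 3.1.** A *region hierarchy* is a rooted forest of connected vertex sets, called *regions*, whose roots are the components of $K$. A region is *grounded* if it contains a foot. A grounded region $R$ has a nonempty subset $Z_R$, and its children are the components of $K[R\setminus Z_R]$. All other regions are leaves, called *pockets*. We require:

- [Fences.] Every region has at most six stems, its *fences*, such that each neighbor of the region is within distance $1$ of a fence.
- [Marks.] Every grounded region $R$ has a set $M_R\subseteq V(K)$ of $k^{O(1)}$ *marks*. Each vertex of $Z_R$ is within distance $1$ of a mark, and within distance $O(k)$ of a foot in $Z_R$.
- [Twins.] Let $Q$ be a grounded child of $R$. If $a,a'\in Q$ and $q,q'\in V(K)\setminus R$ have pairwise distances at most $k^2$, then
$$\delta(a,q')+\delta(a',q)\le\delta(a,q)+\delta(a',q')+10.$$

**Lemma 3.2.** *Let $R$ be a connected set with the fence property, and let $v\in R$. If $R$ contains no foot, then $v$ is within distance $h(v)-s+2$ of the foot of a fence. Otherwise $v$ is within distance $O(k)$ of a foot in $R$.*

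*Proof.* Suppose the stem of $v$ leaves $R$. Follow it to its first vertex outside $R$, walk at most $1$ to a fence, and descend that fence. The total length is at most $h(v)-s+2$. This proves the first claim.

For the second claim, walk inside $R$ from $v$ towards a foot. Stop at the first vertex whose stem lies in $R$. All earlier vertices lie in six balls of radius $k+2$. Hence the stopping vertex, and also the foot of its stem, is within distance $O(k)$ of $v$. ∎

The feet of the fences of a pocket are thus anchors, as required by Theorem 2.6. To construct the hierarchy we need one topological lemma.

**Lemma 3.3.** *Let the vertices of a plane graph be partitioned into three sets $A,B,C$, each spanned by a tree. There is a union $Y$ of at most four paths of these trees with the following property. A connected subgraph that avoids $Y$ and meets both $A$ and $B$ has no vertex adjacent to $C$.*

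*Proof.* We first find a union $Y_{AB}\subseteq A\cup B$ of at most two tree paths whose deletion separates $C$ from all remaining $A$–$B$ edges. If there is at most one such edge, delete an endpoint of it.

Otherwise contract the trees of $A$ and $B$. The $A$–$B$ edges become parallel, and the connected set $C$ lies between two consecutive ones. These two edges and the two tree paths joining their ends form a cycle. It has $C$ on one side and all other $A$–$B$ edges on the other. Let $Y_{AB}$ be its vertex set.

Define $Y_{AC}$ likewise, and put $Y=Y_{AB}\cup Y_{AC}$. A subgraph as in the statement contains an edge leaving $A$. This is not an $A$–$C$ edge, because the subgraph meets $B$ and avoids $Y_{AC}$. So it is an $A$–$B$ edge. As $Y_{AB}$ is disjoint from $C$, the subgraph has no vertex adjacent to $C$. ∎

**Lemma 3.4.** *A region hierarchy exists.*

*Proof.* The roots need no fences. Let $R$ be a grounded region with fences. Choose a net on each fence in its component of $K$, and call these $O(k)$ vertices *portals*. Every neighbor of $R$ is within distance $2$ of a portal.

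**Construction.** For portals $p,p'$ and an integer $j$ with $|j|\le3k^2$, put $f=\delta(\cdot,p)-\delta(\cdot,p')$ and
$$A_0=\{v:\delta(v,p)\le2k^2,\ f(v)\le j\},\qquad B_0=\{v:\delta(v,p')\le2k^2,\ f(v)>j\}.$$
Suppose both sets are nonempty. The function $f$ does not increase along shortest paths to $p$, and does not decrease along shortest paths to $p'$. So $A_0$ and $B_0$ are spanned by shortest-path trees rooted at $p$ and $p'$.

Give every other vertex of $K$ its parent in the shortest-path tree from $\rho$, which is $\hat\rho$ in the case of a foot. This partitions $K^+$ into three trees of radius $O(k^2)$, rooted at $p$, $p'$ and $\hat\rho$. Apply Lemma 3.3. Let $Y^*$ be the union of the resulting paths over all $p,p',j$, with $\hat\rho$ removed.

Let $M$ consist of:

- a net on each path forming $Y^*$;
- the top vertex of each fence of $R$;
- a nearest foot of $R$ for each portal, and one arbitrary foot of $R$.

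Apply Fact 2.2(b) to $M$ in $G$, obtaining a union $X$ of $k^{O(1)}$ root paths. Put $Z_R=R\cap(X\cup Y^*)$. Let $M_R$ consist of $M$ and a net on each stem forming $X\cap V(K)$.

**[Fences.]** A child $Q$ lies in a component $C$ of $G-X$, and the neighbors of $C$ lie on six root paths. Take their parts in $K$ as the fences of $Q$. A neighbor of $Q$ belongs to $Z_R$ or is a neighbor of $R$. In both cases it has a path in $K$ of length at most $1$ to $X$. The first vertex of $X$ on this path is a neighbor of $C$, so it lies on a fence.

**[Marks.]** Every $z\in Z_R$ is within distance $1$ of a mark. Walk to that mark and descend its stem, which lies in $X$. If the walk stays in $R$, it ends at a foot in $Z_R$. Otherwise $z$ is within distance $k+3$ of a portal. By Lemma 3.2, the foot chosen for that portal is within distance $O(k)$ of $z$, and this foot lies in $Z_R$.

**[Twins.]** Suppose the inequality fails. Shortest paths from $a$ to $q$ and from $a'$ to $q'$ come within distance $2$ of portals $p$ and $p'$, respectively. Therefore
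$$\begin{aligned}\delta(a,p')+\delta(a',p)&\ge\delta(a,q')+\delta(a',q)-\delta(p',q')-\delta(p,q)\\&>\bigl(\delta(a,q)-\delta(p,q)\bigr)+\bigl(\delta(a',q')-\delta(p',q')\bigr)+10\\&\ge\delta(a,p)+\delta(a',p')+2.\end{aligned}$$
So $f(a')>f(a)+2$. For $j=\lceil f(a)\rceil$ we get $a\in A_0$ and $a'\in B_0$. But $Q$ is connected, avoids $Y^*$, and contains a neighbor of $\hat\rho$. This contradicts Lemma 3.3. ∎

## 4 Constructing trees from the hierarchy

We prove the covering property of Theorem 2.6. We may assume $\mu\ge100$.

For each demanded pair $u,v$, fix a path $\gamma$ as in the definition and a vertex $w\in\gamma$ with $d(w,x)\le\mu$. Subpaths of $\gamma$ are shortest paths in both $G$ and $K$. The *home* of the pair is the deepest region $R$ containing $\gamma$, and the *level* of the pair is the depth of $R$. The home is grounded, and $\gamma$ contains a vertex $z\in Z_R$. Fix a mark $\hat z\in M_R$ with $\delta(z,\hat z)\le1$.

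### 4.1 Gates

Let $i_0$ be the least level of a demanded pair, attained with home $R^*$. The mark property gives a foot $o\in Z_{R^*}$ within $\delta$-distance $O(k)$ of $W$. No region of depth greater than $i_0$ contains $o$. We apply the twin property and its consequences only to vertices within $\delta$-distance $O(k)$ of $o$, so its distance restriction always holds.

Fix a shortest-path tree from $o$ in $K$, and let $\pi_a$ be its path from $a$ to $o$. Define
$$D(a)=\delta(a,o),\qquad F_q(a)=\delta(a,q)-D(a),\qquad\sigma(a,c)=\delta(a,c)+D(c)-D(a).$$
The function $F_q$ is nondecreasing along each $\pi_a$. The *slack* $\sigma(a,c)$ is the cost of visiting $c$ on the way from $a$ to $o$. It is nonnegative, satisfies the triangle inequality, and vanishes for $c\in\pi_a$. Also,
$$\delta(a,c)+\delta(c,q)-D(a)=\sigma(a,c)+F_q(c).\tag{1}$$

Write $\mathrm{Pa}(Q)$ for the parent of $Q$. If $Q$ is grounded and has depth at least $i_0+2$, the twin property for the targets $q$ and $o$ gives
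$$|F_q(a)-F_q(b)|\le10\qquad\text{for }a,b\in Q,\ q\notin\mathrm{Pa}(Q).\tag{2}$$
Call a region *deep* if it is grounded, meets $W$, and has depth at least $i_0+3$.

**Lemma 4.1.** *Let $Q$ be deep and $a\in Q$. Let $y$ be the last vertex of $\pi_a$ before it first leaves $\mathrm{Pa}(Q)$. Then*
$$\delta(b,y)+\delta(y,q)\le\delta(b,q)+22\qquad\text{for }b\in Q,\ q\notin\mathrm{Pa}(\mathrm{Pa}(Q)).$$
*In particular, $\sigma(b,y)\le22$.*

*Proof.* Let $y^+$ follow $y$ on $\pi_a$. By (2), $F_{y^+}(b)\le F_{y^+}(a)+10=10-D(y^+)$. So $\sigma(b,y^+)\le10$, and hence $\sigma(b,y)\le12$. Applying (2) to $\mathrm{Pa}(Q)$ gives $F_q(y)\le F_q(b)+10$. Add these two bounds and use (1). ∎

For each deep $Q$, use Lemma 3.2 to choose a foot $p(Q)\in Q$ with $D(p(Q))=O(k)$. The *gate* $y(Q)$ is the vertex given by Lemma 4.1 for $a=p(Q)$.

For $u\in W$, let $R_j(u)$ be the region of depth $j$ containing $u$. Let $i_1(u)$ be the largest depth at which this region is grounded. The *levels of $u$* are $i_0,\dots,i_1(u)$. When $R_j(u)$ is deep, write $y_j=y_j(u)$ for its gate. Since $y_j\in R_{j-1}(u)$, Lemma 4.1 gives, for $i<j$,
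$$\sigma(u,y_j)\le22,\qquad\sigma(y_j,y_i)\le22,\qquad\delta(u,y_j)+\delta(y_j,y_i)\le\delta(u,y_i)+44.\tag{3}$$
The third bound follows from the first two. The next lemma prevents such errors from accumulating in a tree.

**Lemma 4.2.** *Let a rooted tree have its nodes labeled by vertices with $D=O(k)$. Suppose $\sigma(a,b)\le C=O(1)$ whenever $b$ is an ancestor of $a$. Then it can be given edge lengths so that its diameter is $O(k)$, $d_T\ge\delta-4C$, and for such pairs*
$$d_T(a,b)\le D(a)-D(b)+C\le\delta(a,b)+C.$$

*Proof.* Let $\tilde D(a)$ be the maximum of $D$ over $a$ and its ancestors. Then $D\le\tilde D\le D+C$, and $\tilde D$ does not increase towards the root. Give each edge the difference of the $\tilde D$-values at its ends.

For an ancestor $b$ of $a$, the distance $d_T(a,b)$ is within $C$ of $D(a)-D(b)$. In particular it is at least $\delta(a,b)-2C$. Applying this at a lowest common ancestor gives $d_T\ge\delta-4C$. ∎

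A level $i$ of $u$ is *idle* if $y_i$ and $y_{i+3}$ exist and $D(y_{i+3})\le D(y_i)+30$. Otherwise it is *active*. A demanded pair of level $i$ is *hard* if $i$ is active for both endpoints and no grounded region of depth $i+3$ contains both endpoints.

**Lemma 4.3.** *One partial tree serves all demanded pairs that are not hard.*

*Proof.* Take the forest of deep regions, labeled by their gates, and add a root labeled $o$. Hang each $u\in W$ below the deepest deep region containing it, or below the root if there is none. By Lemma 4.1 we may apply Lemma 4.2 with $C=22$.

Let $u,v$ have level $i$. If $y_{i+3}(u)$ exists, Lemma 4.1 with $q=z$ shows that visiting it lengthens $\gamma$ by at most $22$. If $v\in R_{i+3}(u)$, this gate is a common ancestor of $u$ and $v$, so the pair is served. If $i$ is idle for $u$, then by (3) this gate is within distance $52$ of the common ancestor $y_i$, and the pair is again served. ∎

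The *name* of a grounded region $R$ of depth $i\ge i_0$ meeting $W$ is $(i\bmod3,\lfloor D(y(R))\rfloor)$. The second entry is $-1$ if $R$ is not deep. There are $O(k)$ names.

**Observation 4.4.** *The regions $R_i(u)$ at the active levels of $u$ have distinct names.*

Indeed, let $i<j$ be active and congruent modulo $3$. Then $y_{i+3}$ and $y_j$ exist. If $y_i$ also exists, (3) gives $D(y_j)\ge D(y_{i+3})-22>D(y_i)+8$.

### 4.2 Special levels and requests

Put $H=d(\cdot,x)$ and
$$\alpha_u(c)=\delta(u,c)+H(c)-H(u),\qquad\beta_u(c)=\delta(u,c)-H(c)-H(u).$$
Since $H$ is $1$-Lipschitz, $\alpha_u\ge0$, and
$$\delta(u,c)+\delta(c,c')\le\delta(u,c')+C\ \Longrightarrow\ \alpha_u(c)\le\alpha_u(c')+C,\ \ \beta_u(c)\le\beta_u(c')+C.\tag{4}$$
For a demanded pair $u,v$, the triangle inequality in $G$ gives
$$\alpha_u(w)\le2\mu,\quad\beta_u(w)\ge-2\mu,\quad\beta_u(z)\le0,\quad0\le H(u)+H(v)-\delta(u,v)\le2\mu.\tag{5}$$

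Let $j_\alpha(u)$ be the largest $j$ with $\alpha_u(y_j)>3\mu$. Let $j_\beta(u)$ be the largest $j$ with $\beta_u(y_j)>\mu$. In either case use $i_0+2$ if there is no such $j$.

A level of $u$ is *special* if it is within $5$ of one of $i_0$, $i_1(u)$, $j_\alpha(u)$, $j_\beta(u)$. Otherwise it is *ordinary*. Each vertex has at most $44$ special levels.

**Lemma 4.5.** *Let a demanded pair $u,v$ have home $R$ and a level $i$ that is ordinary for $u$. Put $y=y(R)$.*

*(a) We have $j_\beta(u)<i$. If $z$ lies between $u$ and $w$ on $\gamma$, then also $j_\alpha(u)<i$.*

*(b) $F_v(u)$ is within $O(\mu)$ of one of the two numbers $H(v)-D(y)\pm H(y)$.*

*Proof.* (a) For $j\ge i+3$, Lemma 4.1 and (4) give $\beta_u(y_j)\le\beta_u(z)+22\le\mu$. So $j_\beta(u)<i+3$, and since $i$ is ordinary, $j_\beta(u)<i$. If $z$ lies between $u$ and $w$, then $\alpha_u(z)\le2\mu$, and the same argument applies to $\alpha_u$.

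(b) We claim that $\alpha_u(y)\le3\mu$ or $|\beta_u(y)|\le3\mu$. If $z$ lies between $u$ and $w$, this follows from (a). If $w\notin R_{i+3}(u)$, then $\alpha_u(y_j)\le\alpha_u(w)+22\le3\mu$ for all $j\ge i+5$, so again $j_\alpha(u)<i$.

In the remaining case, $w$ belongs to $R_{i+3}(u)$ and lies between $u$ and $z$. Lemma 4.1 with $b=w$ and $q=z$ yields
$$\delta(u,w)+\delta(w,y_{i+3})\le\delta(u,z)-\delta(y_{i+3},z)+22\le\delta(u,y_{i+3})+22.$$
By (3) and (4), $\beta_u(y)\ge\beta_u(w)-66\ge-3\mu$. By (a), $\beta_u(y)\le\mu$. The claim follows.

Thus $H(u)-\delta(u,y)=\pm H(y)+O(\mu)$. Combine this with $D(u)=\delta(u,y)+D(y)+O(1)$ and the last bound in (5). ∎

**Lemma 4.6.** *Each $v\in W$ can be given $O(\mu)$ **requests** $(i,\theta)$, where $i$ is active for $v$ and $\theta$ is an integer, so that the following holds. Suppose a hard pair has a level $i$ that is ordinary for at least one endpoint. Then its endpoints can be called $u,v$ so that $i$ is ordinary for $u$ and $(i,\lceil F_v(u)\rceil)$ is a request of $v$.*

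*Proof.* Call an ordinary level $i$ of $v$ *close* if, for some $j\in\{j_\alpha(v)+1,\ j_\beta(v)+1\}$,
$$j\le i\quad\text{and}\quad D(y_i)\le D(y_j)+4\mu.$$
Give $v$ the request $(i,\lceil F_v(u)\rceil)$ for every hard pair $u,v$ whose level $i$ is ordinary for $u$, and special or close for $v$.

**Every pair is included.** It suffices to consider a level $i$ that is ordinary for both endpoints. Name them so that $z$ lies between $u$ and $w$. By Lemma 4.5(a), the index $j=1+\max(j_\alpha(u),j_\beta(v))$ is at most $i$. The gates $y_j$ and $y_i$ are common to $u$ and $v$. By (3),
$$\delta(u,y_j)\ge D(u)-D(y_j)\ge\delta(u,y_i)+D(y_i)-D(y_j)-22,$$
and likewise for $v$. Together with (5), this gives
$$4\mu\ge\alpha_u(y_j)+\beta_v(y_j)\ge2\bigl(D(y_i)-D(y_j)\bigr)-2\mu-44.$$
So $i$ is close for the endpoint that determines $j$. That endpoint makes the required request.

**There are few requests.** By Lemma 4.5(b), any one level contributes $O(\mu)$ requests to $v$. This accounts for the special levels.

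For an active close level $i$ of $v$, put $\ell_i=D(y_{i+3})-D(y_i)>30$. Visiting $y_{i+3}(v)$ lengthens $\gamma$ by at most $22$, and $\delta(y_{i+3},y_i)\le\ell_i+22$. So visiting $y_i$ lengthens $\gamma$ by $O(\ell_i)$. By (1) and (3), $F_v(u)=F_v(y_i)+O(\ell_i)$. Hence level $i$ contributes $O(\ell_i)$ requests.

Fix one of the two values of $j$ and a residue modulo $3$. If $i<i'$ are active close levels of this kind, then
$$D(y_{i'})\ge D(y_{i+3})-22\ge D(y_i)+\ell_i/4.$$
All the values $D(y_i)$ at these levels lie in $[D(y_j)-22,\ D(y_j)+4\mu]$. So the $\ell_i$, except the last one, sum to $O(\mu)$. The last level also contributes $O(\mu)$ requests. ∎

### 4.3 Covering special levels by stars

**Lemma 4.7.** *$O(\mu\log^3k)$ partial trees serve all hard pairs whose level is special for both endpoints.*

*Proof.* **Separator paths.** Fix a shortest-path tree of $G$ rooted at $x$. For each grounded region $R$, run the following process, starting with the single part $V$. In each round, for every part $C$ that meets $M_R$, take the bag given by Fact 2.2(a) for $M_R\cap C$. The vertices of $C$ *see* its three paths in this round. Replace $C$ by the components that remain after deleting the bag from $G[C]$. After $O(\log k)$ rounds no mark remains.

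Consider a pair with home $R$. The path $\gamma$, together with a shortest path from $z$ to $\hat z$, is connected and contains a mark. In some round this set lies in one part and meets a path $P$ seen by that part. Let $S_P$ be a net of $P$ containing $x$, ordered by distance from $x$. Both endpoints see $P$, and some $c\in S_P$ is within distance $2$ of $\gamma$.

**Hubs.** The *profile* of $u$ is the vector $(\lceil d(u,b)\rceil)_{b\in S_P}$. There are $k^{O(1)}$ profiles. To see this, attach to each $b\in S_P$ pendant edges of lengths $1,\dots,2k+1$. The profile of $u$ is determined by which new leaves lie in its ball of radius $2k+1$. Now apply Fact 2.4 and the Sauer–Shelah lemma.

Choose one representative for each profile, and let $\bar u$ represent $u$. On $S_P$ define
$$A_u(b)=d(\bar u,b)+H(b)-H(\bar u),\qquad B_u(b)=H(b)+H(\bar u)-d(\bar u,b).$$
Both functions are nonnegative and nondecreasing, and
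$$d(u,b)+d(b,v)=H(u)+H(v)+A_u(b)-B_v(b)+O(1).\tag{6}$$
For each integer $0\le t\le3\mu$, select the last $b$ with $A_u(b)\le t$ and the first $b$ with $B_u(b)\ge t$, when they exist. The *hubs* of $u$ are the selected vertices and their ancestors in a fixed balanced binary search tree on $S_P$. There are $O(\mu\log k)$ hubs, and they depend only on the profile.

Name the endpoints of our pair so that the vertex of $\gamma$ near $c$ lies between $u$ and $w$. By (4) and (5), both $A_u(c)$ and $B_v(c)$ are at most $2\mu+6$. Let $c_u$ be the last vertex with $A_u\le\lceil A_u(c)\rceil$. Let $c_v$ be the first vertex with $B_v\ge\lfloor B_v(c)\rfloor$.

Then $c_v\le c\le c_u$. The lowest common ancestor $c^*$ of $c_v$ and $c_u$ lies between them and is a hub of both endpoints. It satisfies $A_u(c^*)-B_v(c^*)\le A_u(c)-B_v(c)+2$. By (6), a star centered at $c^*$ and containing $u,v$ serves the pair.

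**Assigning stars to trees.** We use random orders, as for scrambling permutations [Spe71]. Let $L=\lceil C\mu\log^2k\rceil$ for a large constant $C$. Choose $L$ independent random orders of the names. By a Chernoff bound we can fix them so that, for every set of at most $88$ names, each of its names comes first in at least $L/200$ orders.

Next, for each path $P$ separately, choose $L$ independent random orders of $S_P$. Fix two profiles, a common hub, a set of at most $88$ names, and one name in this set. We want an index $\tau\le L$ at which the name comes first in its set and the hub comes first among the hubs of both profiles. This fails with probability $\exp(-\Omega(L/(\mu\log k)))$. There are $k^{O(1)}$ choices, so some orders of $S_P$ work for all of them.

For each round, each of the three path indices, and each $\tau$, form disjoint stars as follows.

1. Each $u\in W$ considers its regions at active special levels, and picks the one whose name is first in order $\tau$.
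2. It takes the path that it sees for this region, round and path index, if there is one.
3. It joins its first hub on that path in order $\tau$, by an edge whose length is their distance in $G$.

Merge these stars. By Observation 4.4 and the choice of orders, for some $\tau$ both endpoints of our pair pick their home and then $c^*$. We used $O(L\log k)$ trees. ∎

### 4.4 Covering the remaining pairs

Fix a deep region $R$ of depth $i$. Its *members* are the deep regions of depth $i+4$ inside $R$. List them as $Q_1,\dots,Q_n$ so that $o,p_1,\dots,p_n$ appear in this cyclic order around $\hat\rho$, where $p_t=p(Q_t)$. Write $\pi_t$ for $\pi_{p_t}$.

**Lemma 4.8.** *Every vertex $q$ in the component of $o$ has a half-integer position $\mathrm{pos}(q)$ with the following property. If $t\le e<\mathrm{pos}(q)$ or $\mathrm{pos}(q)<e\le t$, then every walk in $K$ from $p_t$ to $q$ meets $\pi_e$. In that case $F_q(p_e)\le F_q(p_t)$.*

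*Proof.* Consider the tree $\bigcup_t\pi_t$ together with the edges from $\hat\rho$ to $o,p_1,\dots,p_n$. This plane graph has one face for each angle at $\hat\rho$. Number the faces $\frac12,\frac32,\dots,n+\frac12$. Let $\mathrm{pos}(q)$ be a face whose closure contains $q$.

The cycle formed by $\pi_e$ and $\hat\rho$ separates the faces numbered below $e$ from those numbered above $e$. The vertex $p_t$ lies on the faces $t\pm\frac12$. A walk in $K$ avoids $\hat\rho$, so it must meet $\pi_e$. If a shortest such walk meets $\pi_e$ at $c$, then $F_q(p_e)\le F_q(c)\le F_q(p_t)$, by (1). ∎

**Atoms and blocks.** Consider each mark $q\in M_R$ within $\delta$-distance $1$ of $W$. Cut the sequence $1,\dots,n$ at $\mathrm{pos}(q)$ and wherever $\lfloor F_q(p_t)\rfloor$ changes. Since $|F_q|\le D(q)=O(k)$, Lemma 4.8 shows that each mark causes $O(k)$ cuts. Call the resulting $k^{O(1)}$ intervals *atoms*. For $g=0,1,\dots,O(\log k)$, group the atoms from left to right into *blocks of rank $g$*, each with $2^g$ atoms except possibly the last.

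**Tracks.** A block has a left and a right *track*, corresponding to its first and last index $e$. The track is the initial part of $\pi_e$ before it first leaves $\mathrm{Pa}(R)$.

For $t$ in the block, the *entry* of $Q_t$ is the first vertex $c$ of the track with $\sigma(y(Q_t),c)\le35$. It exists, because the last vertex of the track qualifies by Lemma 4.1 for $R$.

**Lemma 4.9.** *Let $u,v$ be a demanded pair with home $R$, and let $u\in Q_t$. Let $e$ be an end of a block $J$ containing $t$. Suppose one of the following holds.*

*(a) $J$ is an atom, and $e$ is its end facing $\mathrm{pos}(\hat z)$.*

*(b) $J$ lies on one side of $\mathrm{pos}(v)$, the end $e$ faces $\mathrm{pos}(v)$, and $F_v(p_e)\ge F_v(u)-11$.*

*Then the entry $c^*$ of $Q_t$ on the track of $e$ satisfies $F_v(c^*)\le F_v(u)+24$.*

*Proof.* Put $y=y(Q_t)$. Let $\omega$ be a shortest path in $K$ from $y$ to $\hat z$, followed by one from $\hat z$ to $v$. By Lemma 4.1, its length is at most
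$$\delta(u,v)-\delta(u,y)+24\le F_v(u)+D(y)+24.$$
So (1) gives, for every $c\in\omega$,
$$\sigma(y,c)+F_v(c)\le F_v(u)+24.\tag{7}$$
It suffices to find $c\in\omega\cap\pi_e$ with $\sigma(y,c)\le35$. The entry then comes no later than $c$ on $\pi_e$, and $F_v$ is nondecreasing along $\pi_e$.

To apply Lemma 4.8, prefix $\omega$ by the part of $\pi_t$ from $p_t$ to $y$. If this prefix meets $\pi_e$, then $y\in\pi_e$, since the two tree paths merge. So an intersection can always be taken on $\omega$ itself.

In case (b), Lemma 4.8 gives $c\in\omega\cap\pi_e$. We have $F_v(c)\ge F_v(p_e)\ge F_v(u)-11$, so (7) yields $\sigma(y,c)\le35$.

In case (a), it gives $c\in\pi_e$ on the shortest path from $y$ to $\hat z$. By (1),
$$\sigma(y,c)=F_{\hat z}(y)-F_{\hat z}(c)\le F_{\hat z}(y)-F_{\hat z}(p_e).$$
Both $y$ and $p_t$ lie in $\mathrm{Pa}(Q_t)$, so (2) with target $z$ gives $F_{\hat z}(y)\le F_{\hat z}(p_t)+12$. As $t$ and $e$ lie in one atom, $\sigma(y,c)\le13$. ∎

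**Lemma 4.10.** *$O(\mu\log^2k)$ partial trees serve all hard pairs whose level is ordinary for at least one endpoint.*

*Proof.* **Skeletons.** Fix a residue modulo $5$, a rank, and a side (left or right). There are $O(\log k)$ choices. Call a deep region *selected* if its depth has that residue.

We build a rooted tree, the *skeleton*. It has a root labeled $o$ and a leaf for each $u\in W$. It also has a separate copy of each track of the chosen rank and side in each selected region. A member of a selected region has one entry among these copies. Parents are assigned as follows.

- Each track is directed towards its last vertex.
- The last vertex of a track of $R$ hangs below the entry of $\mathrm{Pa}(R)$, if $\mathrm{Pa}(R)$ is a member of a selected region. Otherwise it hangs below the root.
- The leaf $u$ hangs below the entry of the deepest member of a selected region that contains $u$. If there is none, it hangs below the root.

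Thus the ancestors of $u$ include the entries of all such members containing $u$.

Consider a node $a$ with an ancestor $b$. If $b$ is the root or lies on the same track as $a$, then $\sigma(a,b)=0$. Otherwise the path from $a$ reaches the track of $b$ at the entry $c$ of a member $Q$ that contains the label of $a$. Then
$$\sigma(a,b)\le\sigma(a,y(Q))+\sigma(y(Q),c)\le57.$$
So Lemma 4.2 makes the skeleton a partial tree. It remains one if any leaves $v\in W$ are moved to track nodes $c$, with edges of length $\delta(v,c)$.

**Attachments.** Let $(i,\theta)$ be a request of $v$, and consider the members of $R_i(v)$. By Lemma 4.8, the set
$$I=\{t:\ \theta-11\le F_v(p_t)\le\theta+10\}$$
consists of at most one interval on each side of $\mathrm{pos}(v)$. For each interval, take the maximal blocks contained in it and the atoms containing its two ends. These blocks cover $I$, and there are $O(1)$ of each rank.

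On both tracks of each of these blocks, take the last vertex with $F_v\le\theta+24$, if there is one. Call it an *attachment* of $v$. By Lemma 4.6, $v$ has $O(\mu)$ attachments in each skeleton.

Now take a hard pair $u,v$ as in Lemma 4.6, with home $R$, level $i$, and $\theta=\lceil F_v(u)\rceil$. Since $i$ is ordinary for $u$, the vertex $u$ lies in a member $Q_t$. Since the pair is hard, $v\notin\mathrm{Pa}(Q_t)$. So (2) gives $t\in I$.

One of the chosen blocks therefore contains $t$ and has a track satisfying Lemma 4.9. The attachment $c$ of $v$ on that track is at or after the entry of $Q_t$, so it is an ancestor of $u$. If $v$ is moved to $c$ and $u$ stays in place, their tree distance is at most
$$D(u)-D(c)+\delta(c,v)+O(1)=D(u)+F_v(c)+O(1)\le\delta(u,v)+O(1).\tag{8}$$

**Deciding which leaves move.** In each skeleton, number the attachments of every vertex. Fix a number $\nu=O(\mu)$, and give each vertex a *tag*. If it has no $\nu$-th attachment, its tag is blank. Otherwise let $R'$ be the region whose track contains that attachment. The tag records the name of $R'$ and the atom of the member of $R'$ containing the vertex, or "none" if there is no such member.

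Tags can be encoded by $O(\log k)$ bits. For each bit position and bit value, create a tree by moving all vertices with a nonblank tag having that bit value to their $\nu$-th attachments. Keep the unmodified skeletons too. Altogether we have $O(\mu\log^2k)$ trees.

Suppose the attachment in (8) has number $\nu$. If the tags of $u$ and $v$ differ, some tree moves $v$ and leaves $u$ in place. That tree serves the pair.

If the tags agree, Observation 4.4 shows that both refer to $R$. So $u$ and $v$ lie in members of the same atom. Apply Lemma 4.9(a) to both orderings of the pair. It gives the same track both times. In the unmodified skeleton containing that track, the later of the two entries is a common ancestor $c$. By symmetry, assume it is the entry for $u$. Then
$$d_T(u,v)\le D(u)-D(c)+\delta(v,c)+O(1)=D(u)+F_v(c)+O(1)\le\delta(u,v)+O(1).$$
So the pair is served in this case as well. ∎

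Lemmas 4.3, 4.7 and 4.10 prove the covering property. This completes the proofs of Theorems 2.6, 2.5 and 1.2.

## 5 A lower bound for graphs of treewidth two

*Proof of Theorem 1.3.* Put $k=\lfloor1/(2\varepsilon)\rfloor$ and $n=\lceil k\ln k\rceil$. For $1\le i\le n$, define
$$\lambda_i=(1+1/k)^{i-1},\qquad L_i=\lambda_1+\dots+\lambda_{i-1}.$$
Then $L_i\le k\lambda_i$ and $1\le\lambda_i\le k$.

**Construction.** Take a complete $N$-ary tree of height $n(2k+1)$, where $N=k^{2nk}+1$. Divide its edges into $n$ layers of height $2k+1$, numbered from the leaves upwards. Give the edges of layer $i$ length $\lambda_i$. Join each vertex at the top of layer $i$ to all its descendants at the bottom of that layer, by new edges of length $\lambda_i$.

A top vertex and its descendants within the layer induce a forest plus one vertex. These pieces are glued at cut vertices. So the graph has treewidth two, and in particular it is planar.

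For $1\le j\le k$, a vertex has *type* $(i,j)$ if it is $j$ tree edges above the bottom of layer $i$. Such a vertex $y$ is at distance
$$r_y=L_i+j\lambda_i\le2k\lambda_i$$
from every leaf below it. Its distance to the top of its layer is $(j+1)\lambda_i$.

Let $y'$ be a proper ancestor of $y$, of type $(i',j')$. Let $x'$ be a leaf below $y'$ whose lowest common ancestor with $y$ is $y'$. Then
$$d(y,x')\ge r_y+2(L_{i'}-L_i)+2\lambda_{i'}.\tag{9}$$
If $i'=i$, this holds because reaching a bottom vertex of the layer that is not below $y$ takes at least $j+2$ edges. If $i'>i$, the path must reach the top of layer $i$, climb to the bottom of layer $i'$, move to another bottom vertex of that layer, and descend. These steps cost at least $(j+1)\lambda_i$, $L_{i'}-L_{i+1}$, $2\lambda_{i'}$ and $L_{i'}$, respectively.

**A homogeneous subtree.** Consider a $(1+\varepsilon)$-tree cover. We may assume it has at most $k^2$ trees. For each leaf $x$ and each type $(i,j)$, let $y$ be the ancestor of $x$ of that type. Since $\varepsilon r_y\le\lambda_i$, we can choose a tree $T$ of the cover with
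$$d_T(x,y)\le r_y+\lambda_i.\tag{10}$$
Color $x$ by its list of $nk$ choices. There are fewer than $N$ colors. Working upwards, give each vertex a color shared by two of its children. This yields a complete binary subtree of full height whose leaves all have one color.

From now on, use only the vertices of this subtree. Each type is assigned to one tree of the cover, which satisfies (10) for all leaves.

**The potential.** Fix a tree $T$ of the cover. Let $(i_1,j_1),\dots,(i_m,j_m)$ be its assigned types, from bottom to top. Let $y_1,\dots,y_m$ be the ancestors of a fixed leaf with these types. Let $\Delta_t$ be the $T$-diameter of the set of leaves below $y_t$, and put $E_t=\Delta_t-2L_{i_t}$. Domination and (10) give, respectively,
$$E_1\ge2\lambda_{i_1}\ge2,\qquad E_t\le2(j_t+1)\lambda_{i_t}.\tag{11}$$

For $t<m$, choose leaves $x_1,x_2$ below $y=y_t$ with $d_T(x_1,x_2)=\Delta_t$. Choose $x'$ as in (9) for $y'=y_{t+1}$. The four-point inequality for tree metrics gives
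$$\begin{aligned}\Delta_t+d_T(x',y)&\le\max\{d_T(x_1,x')+d_T(x_2,y),\ d_T(x_2,x')+d_T(x_1,y)\}\\&\le\Delta_{t+1}+r_y+\lambda_{i_t}.\end{aligned}$$
By (9) and domination,
$$E_{t+1}-E_t\ge2\lambda_{i_{t+1}}-\lambda_{i_t}\ge\lambda_{i_{t+1}}.$$
Using (11), we obtain
$$\ln\frac{E_{t+1}}{E_t}\ge\frac{E_{t+1}-E_t}{E_{t+1}}\ge\frac1{2(j_{t+1}+1)}.$$
Since $E_m/E_1\le k(k+1)$, it follows that $\sum_t1/(j_t+1)=O(\log k)$ for every tree of the cover.

On the other hand, every type is assigned to some tree. The sum of $1/(j+1)$ over all types is $n\sum_{j=1}^k1/(j+1)=\Omega(k\log^2k)$. Hence the cover has $\Omega(k\log k)$ trees. ∎

## 6 Algorithmic applications

The applications in [CCL+23] use a tree cover as a black box, so Theorem 1.2 improves their dependence on $\varepsilon$ directly. We record two of them.

**Corollary 6.1.** *Let $G$ be an $n$-vertex edge-weighted planar graph, let $\varepsilon\in(0,1/2)$, and put $\tau=\varepsilon^{-1}\log^5(1/\varepsilon)$.*

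- *In the word RAM model, $G$ has a $(1+\varepsilon)$-approximate distance oracle with space $O(n\tau)$ and query time $O(\tau)$.*
- *Every terminal set $S$ in $G$ has a $(1+\varepsilon)$-emulator, not necessarily planar, with $O(|S|\tau)$ edges.*

*Proof.* In each tree, remove non-terminal leaves and suppress non-terminal vertices of degree two. For the emulator, take the union of the resulting trees. For the oracle, take $S=V(G)$, store root distances and a lowest-common-ancestor structure for each tree, and return the smallest tree distance. ∎
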